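\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}

\title{Quadratic Lower Bounds for Randomized Set Agreement}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newenvironment{proof}{\begin{trivlist}\item[]{\bf Proof: }}%
{\hfill\rule{2mm}{2mm}\end{trivlist}}

\newcommand{\E}{\mathrm{E}}
\newcommand{\TV}{\mathrm{TV}}
\newcommand{\KL}{\mathrm{KL}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cO}{\mathcal{O}}

\begin{document}
\maketitle

\begin{abstract}
Randomized wait-free consensus among $n$ processes takes $\Theta(n^2)$
expected total work against a strong adversary. We show that the same
is true of \emph{$k$-set agreement} for every fixed $k$, so that
allowing a constant number of different decisions saves only a
constant factor. The lower bound counts coin flips: a protocol that
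solves $k$-set agreement from multi-writer registers and tolerates $t$
crashes must flip $\Omega(t^2)$ coins in expectation, however many
reads and writes it uses. Even for consensus, this improves the
$\Omega(t^2/\log^2 t)$ bound of Aspnes to the optimal order.

Both results follow from a derandomization theorem, which implies that
every fixed colorless task either has a deterministic wait-free
protocol or requires $\Theta(t^2)$ coin flips. The theorem also gives a
tight trade-off for set agreement between the number of flips and the
probability of success. The constants in our lower bounds decrease
exponentially with $k$.
\end{abstract}

\section{Introduction}
\label{sec:intro}

The \emph{$k$-set agreement} problem was introduced by
Chaudhuri~\cite{Chaudhuri} as a relaxation of consensus. Each of $n$
asynchronous processes starts with an input and must decide the input
of some process, and at most $k$ distinct values may be decided.
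Consensus is the case $k=1$. No deterministic protocol solves consensus
if one process may crash~\cite{FLP,LAA}, and none solves $k$-set
agreement from read/write registers if $k$ processes may
crash~\cite{BG,HS,SZ}. Both problems become solvable when processes can
flip coins, even if their steps are scheduled by a \emph{strong
adversary} that sees the outcome of each flip as soon as it is made.

The cost of such solutions is known for consensus. We would like to
know it for set agreement, and in particular whether permitting two
decisions instead of one makes the problem asymptotically cheaper. We
show that it does not. More generally, for a large class of tasks,
$o(t^2)$ coin flips are of no help at all in tolerating $t$ crashes.

Section~\ref{sec:intro-consensus} reviews what is known about
consensus, Section~\ref{sec:intro-set} explains why those arguments do
not carry over to set agreement, and Section~\ref{sec:approach}
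describes our results and their proof.

\subsection{The cost of randomized consensus}
\label{sec:intro-consensus}

Randomized consensus protocols go back to Ben-Or~\cite{BenOr}. In
shared memory, Aspnes and Herlihy~\cite{AH} obtained polynomial
expected work by having the processes cast random votes. An adversary
that can stop $t$ processes can conceal $t$ votes, and it takes about
$t^2$ votes for the random fluctuation of the total to outweigh them.
Bracha and Rachman~\cite{BR} reduced the expected total number of
register operations to $O(n^2\log n)$, and Attiya and Censor~\cite{AC}
reduced it to $O(n^2)$.

Aspnes~\cite{Aspnes} showed that every consensus protocol that
tolerates $t$ crashes needs $\Omega(t^2/\log^2 t)$ coin flips. Attiya
and Censor~\cite{AC}, building on the synchronous lower bound of
Bar-Joseph and Ben-Or~\cite{BB}, showed that wait-free consensus needs
$\Omega(n^2)$ total work. Their bound counts operations and not flips,
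so it leaves the logarithmic gap in Aspnes's bound in place.

\subsection{Set agreement}
\label{sec:intro-set}

Censor-Hillel~\cite{CH} gave wait-free set agreement protocols for the
strong adversary, including one that reduces $k+1$ values to $k$ with
$O(n^2/k+nk)$ expected total work. We know of no published lower bound
in this model that is superlinear in $n$ for any $k\ge2$.

The lower bounds for consensus are valency arguments. They classify
configurations by the decisions that the adversary can force, and they
extend a single execution while keeping it undecided. Alistarh {\em et
al.}~\cite{AAEGZ} showed that a broad class of such
\emph{extension-based} arguments cannot even prove that deterministic
wait-free $k$-set agreement is impossible when $k\ge2$. The
impossibility proofs instead apply a topological tool, such as
Sperner's lemma, to many executions at once.

One can apply Sperner's lemma to a randomized protocol after fixing its
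coins. This produces a bad schedule for each outcome of the coins. But
the schedule depends on flips that have not yet happened, so the
adversary cannot follow it, and its chance of guessing the schedule
may be exponentially small.

\subsection{Our approach}
\label{sec:approach}

Our main result (Theorem~\ref{thm:main}) applies to any
\emph{colorless task} in which at most $k+1$ distinct inputs occur
together. Suppose that a protocol tolerating $t$ crashes solves the
task within $N$ flips with probability at least $e^{-\Lambda}$, where
$\Lambda\ge2$. We show that if
\[
t \ge 200\,k\,2^k\sqrt{\Lambda N},
\]
then the task has a deterministic wait-free protocol. The model is
described in Section~\ref{sec:model}.

The proof does not construct an adversary. It places executions at the
vertices of a $k$-dimensional grid and chooses their coin flips
\emph{in the protocol's favor}, so that all of them succeed. If the
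executions around each cell of the grid look the same to most
processes, then the decisions of those processes define a continuous
map from inputs to outputs, which is the condition for deterministic
solvability.

The difficulty is that an outcome that helps one execution may harm its
neighbor. Giving the two executions different outcomes uses up a
process, which can now tell them apart. In Sections~\ref{sec:blocks}
and~\ref{sec:advancing} we control this loss by a recursive
construction. Roughly speaking, a single execution can be kept
successful by altering an expected $O(\sqrt{\Lambda N})$ of its flips.
Two executions that share a schedule and a source of coins therefore
differ in few processes on average. By altering a few more flips, we
ensure that they \emph{always} differ in few processes. The pair then
satisfies the same kind of guarantee as a single execution, so pairs
can be paired in turn, and $k$ levels of pairing give a $k$-dimensional
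cube.

In Section~\ref{sec:grids} we let each cell of the grid advance in its
own way, and we fill the gaps by subdividing the grid. A process that
is stopped in a cell keeps running in those faces of the cell that
agree on its state. As a result, the loss of processes does not
accumulate, however many subdivisions are needed.

Section~\ref{sec:applications} derives the consequences. For fixed $k$,
we show that $k$-set agreement takes $\Theta(t^2)$ expected flips, and
$\Theta(n^2)$ expected total work in the wait-free case. We also show
that the best probability of solving it within $N$ flips is
$\exp(-\Theta(t^2/N))$, for $N$ ranging from order $t$ to order $t^2$.
Section~\ref{sec:conclusions} discusses related techniques and the
dependence on $k$, which we do not determine.

\section{Model}
\label{sec:model}

Processes $1,\ldots,n$ communicate through atomic multi-writer
multi-reader registers, whose number and size are unrestricted. A
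\emph{step} is a read, a write, or a \emph{flip}, which draws a sample
from an arbitrary distribution on a countable set. The \emph{state} of
a process consists of its name, its input, and the list of its steps
and their results. In particular, a process never returns to an earlier
state. The state determines the next step, including the distribution
if the step is a flip. It also determines whether the process has
decided and on what value. Decisions are irrevocable. For convenience,
a process that has halted is taken to perform dummy reads, which do not
count as work.

An \emph{execution} consists of an input for each process and a finite
or infinite sequence of steps, in which every flip has an outcome of
positive probability. An \emph{adversary} chooses the process that
takes the next step as a function of the execution so far. Fix $t$ with
$1\le t\le n-1$. An adversary is \emph{admissible} if, in every
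infinite execution that it can produce, at most $t$ processes take only
finitely many steps. The case $t=n-1$ is the \emph{wait-free} case.

A \emph{colorless task} is a triple $(\cI,\cO,\Delta)$. Here $\cI$ and
$\cO$ are finite simplicial complexes, and $\Delta$ assigns to each
simplex $S\in\cI$ a nonempty subcomplex $\Delta(S)$ of $\cO$, with
$\Delta(S)\subseteq\Delta(S')$ whenever $S\subseteq S'$. The set $S$ of
inputs in an execution is always a simplex of $\cI$. The decisions in
the execution are \emph{legal} if the set of decided values is empty or
is a simplex of $\Delta(S)$. The \emph{dimension} of the task is the
dimension of $\cI$.

A \emph{continuous solution} is a continuous map $f:|\cI|\to|\cO|$
between geometric realizations such that $f(|S|)\subseteq|\Delta(S)|$
for all $S\in\cI$. We use the colorless form of the asynchronous
computability theorem~\cite{HS,HKR}: a task with a continuous solution
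has a deterministic wait-free protocol for every $n$, and the converse
holds when $n$ exceeds the dimension.

For example, $k$-set agreement on the values $\{0,\ldots,k\}$ is the
task of dimension $k$ in which $\cI$ is the full simplex and
$\Delta(S)$ consists of the subsets of $S$ with at most $k$ elements.
It has no continuous solution. Such a map would send the simplex to its
boundary sphere and each proper face into itself. Its restriction to
the sphere would then be both null-homotopic and homotopic to the
identity.

A protocol \emph{solves} a task if, for all inputs and admissible
adversaries, with probability $1$ the decisions are legal and every
process that takes infinitely many steps decides. Expected costs are
suprema over inputs and admissible adversaries. Our main theorem needs
only a much weaker guarantee.

\begin{definition}
\label{def:protocol}
Let $N\ge1$ be an integer and let $\Lambda\ge2$. An infinite execution
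is \emph{successful} if it contains at most $N$ flips, its decisions
are legal, and every process that takes infinitely many steps decides.
An \emph{$(N,\Lambda)$-protocol} is a protocol whose execution is
successful with probability at least $e^{-\Lambda}$, for all inputs and
admissible adversaries.
\end{definition}

\section{Blocks of executions}
\label{sec:blocks}

Throughout Sections~\ref{sec:blocks}--\ref{sec:grids} we fix a task of
dimension $k\ge1$ and an $(N,\Lambda)$-protocol for it. For
$0\le j\le k$, let
\begin{gather*}
\alpha=1/\Lambda,\qquad s=\sqrt{\Lambda N},\qquad B=100\,k\,2^k s,\\
L_j=20\cdot2^j,\qquad b_j=(100\cdot2^k-80\cdot2^j)\,s.
\end{gather*}
The properties of these numbers that we need are
\begin{equation}
\label{eq:constants}
b_{j-1}=b_j+2L_js\quad(j\ge1),
\qquad\quad
2^k+1\le b_j\le B/k .
\end{equation}

\subsection{The value of an execution}

For a finite execution $C$, let $V(C)$ be the infimum, over admissible
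adversaries that continue from $C$, of the probability that the whole
execution is successful. Flips in $C$ count toward the limit $N$.

\begin{lemma}
\label{lem:value}
Let $C$ be a finite execution.
\begin{enumerate}
\item[(a)] If $C$ has no steps, then $V(C)\ge e^{-\Lambda}$.
\item[(b)] If $V(C)>0$, then $C$ has at most $N$ flips and its
decisions are legal.
\item[(c)] If $C'$ is the possibly random execution obtained by letting
a given process take its next step after $C$, then $\E\,V(C')\ge V(C)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Part (a) restates Definition~\ref{def:protocol}. Part (b) holds because
$C$ is a prefix of a successful execution. For (c), the adversary can
schedule the given process and then follow a strategy that is within
$\epsilon$ of optimal for the resulting $C'$. This adversary is
admissible, so $V(C)\le\E\,V(C')+\epsilon$ for every $\epsilon>0$.
\end{proof}

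\subsection{Good blocks}

For $0\le j\le k$, a \emph{$j$-block} $X$ is a family of finite
executions indexed by $\{0,1\}^j$, called its \emph{corners}. A
\emph{face} of $X$ is obtained by fixing some of the coordinates and
keeping the others in their original order. For $j\ge1$, the
\emph{halves} $X_0$ and $X_1$ are the faces obtained by fixing the
\emph{last} coordinate. Two corners \emph{correspond} if their indices
differ only in the last coordinate. We write
\begin{itemize}
\item $c(X)$ for the number of flips in the corner with index
$(0,\ldots,0)$;
\item $D(X)$ for the set of processes that do not have the same state
in all corners; and
\item $H(X)$, when $j\ge1$, for the set of processes whose states
differ in some pair of corresponding corners.
\end{itemize}

We now define, by recursion on $j$, which blocks are \emph{good},
together with a \emph{slack} $d$ and a \emph{potential} $\varphi$. The
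potential is defined only for good blocks.

\begin{definition}
\label{def:good}
A $0$-block $X$ is a single execution, and its slack is
\begin{equation}
\label{eq:slack0}
d(X)=2e^{\Lambda}V(X)-1+\frac{c(X)}{N}.
\end{equation}
It is good if $V(X)>0$ and $d(X)>0$.

If $j\ge1$ and both halves of a $j$-block $X$ are good, let
$h(X)=\max(0,|H(X)|-b_j)$ and
\begin{equation}
\label{eq:slack}
d(X)=\frac{\varphi(X_0)+\varphi(X_1)-h(X)/s}{L_j}+\frac{c(X)}{N}.
\end{equation}
A $j$-block is good if both of its halves are good and $d(X)>0$.

The potential of a good $j$-block is
\begin{equation}
\label{eq:potential}
\varphi(X)=2\left(d(X)^\alpha+\frac{c(X)}{N}\right)
+\varphi(X_0)+\varphi(X_1),
\end{equation}
where the last two terms are omitted if $j=0$.
\end{definition}

Informally, the first $b_j$ processes that distinguish the halves are
free, and any further ones are charged against the potential of the
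halves. The term $c(X)/N$ supplies a little new slack with each flip.
This lets a block recover even when its slack is arbitrarily close to
zero.

\begin{lemma}
\label{lem:good}
Let $X$ be a $j$-block.
\begin{enumerate}
\item[(a)] If $X$ is good, then $0<\varphi(X)\le10(2^{j+1}-1)$.
\item[(b)] If $j\ge1$, both halves are good, and $|H(X)|\le b_j$, then
$X$ is good.
\item[(c)] If $j\ge1$ and $X$ is good, then $|H(X)|\le b_{j-1}$.
\item[(d)] If $X$ is good, then every face of $X$ is good.
\item[(e)] If $X$ is good, then $|D(X)|\le B$.
\end{enumerate}
\end{lemma}
\begin{proof}
Every corner of a good block has positive value, so a good block has
$c(X)\le N$ by Lemma~\ref{lem:value}(b).

(a) Positivity is immediate. If $j=0$, then $d(X)\le2e^\Lambda$, so
$d(X)^\alpha\le e\sqrt2<4$ and $\varphi(X)\le10$. If $j\ge1$, then by
induction $\varphi(X_0)+\varphi(X_1)\le20(2^j-1)<L_j$. Hence
$d(X)\le2$, and $\varphi(X)\le10+20(2^j-1)=10(2^{j+1}-1)$.

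(b) Here $h(X)=0$, so (\ref{eq:slack}) is positive by (a).

(c) From $d(X)>0$ we get
$h(X)/s<\varphi(X_0)+\varphi(X_1)+L_j<2L_j$. Now apply
(\ref{eq:constants}).

(d) We use induction on $j$. It suffices to consider a face $Y$
obtained by fixing a single coordinate. If this is the last coordinate,
then $Y$ is a half and is good by definition. Otherwise $Y_0$ and $Y_1$
are faces of $X_0$ and $X_1$, so they are good by induction. Also
$H(Y)\subseteq H(X)$, so $|H(Y)|\le b_{j-1}$ by (c). Since $Y$ is a
$(j-1)$-block, it is good by (b).

(e) We have $D(X)=\emptyset$ if $j=0$, and
$D(X)\subseteq D(X_0)\cup H(X)$ otherwise. By (c) and induction,
$|D(X)|\le b_0+\cdots+b_{j-1}\le B$.
\end{proof}

\section{Advancing a block}
\label{sec:advancing}

In this section we show how processes can take steps in a good block
while keeping it good.

\subsection{Reads and writes}

Reads and writes do no harm as long as they create no new differences
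between corners.

\begin{lemma}
\label{lem:deterministic}
Let $X$ be a good block, and let $X'$ be obtained by appending a
possibly empty sequence of reads and writes to each corner. Suppose
that any process with equal states in two corners of $X$ also has equal
states in the same two corners of $X'$. Then $X'$ is good and
$\varphi(X')\ge\varphi(X)$.
\end{lemma}
\begin{proof}
We have $c(X')=c(X)$. For a $0$-block, $V(X')\ge V(X)$ by
Lemma~\ref{lem:value}(c). For a larger block, by induction the halves
remain good and their potentials do not decrease, while
$H(X')\subseteq H(X)$. In both cases $d(X')\ge d(X)$, and the claims
follow.
\end{proof}

\subsection{Coin flips}

A flip can reduce the slack, and some outcomes may have to be excluded.
We reweight the outcomes in proportion to the slack that they leave.
The next lemma says that the more this changes the distribution, the
more it raises the potential. Its use of relative entropy to bound the
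change follows Marton~\cite{Marton}. We write $\TV$ for total variation
distance and $\KL$ for relative entropy.

\begin{lemma}
\label{lem:tilt}
Let $\nu$ be a distribution on a countable set, let $d>0$, and let $Z$
be a bounded function with $\E_\nu Z\ge d+1/N$. Let $Z_+=\max(Z,0)$ and
$z=\E_\nu Z_+$, and define $\pi(\omega)=\nu(\omega)Z_+(\omega)/z$. Then
$\E_\pi Z\ge\E_\nu Z$, and
\begin{equation}
\label{eq:tilt}
\E_\pi Z^\alpha+\frac1N-d^\alpha\ \ge\ \frac{\TV(\pi,\nu)}{s}.
\end{equation}
\end{lemma}
\begin{proof}
We have $z\ge\E_\nu Z\ge d+1/N$, so $\pi$ is well defined. The first
claim follows from $\E_\pi Z=\E_\nu[Z_+^2]/z\ge z$.

Let $\tau=\TV(\pi,\nu)$. Jensen's inequality, followed by Pinsker's
inequality $\KL(\pi\|\nu)\ge2\tau^2$, gives
\[
\E_\pi Z^\alpha
=z^\alpha\,\E_\pi\!\left[(\pi/\nu)^\alpha\right]
\ge z^\alpha e^{\alpha\KL(\pi\|\nu)}
\ge z^\alpha(1+2\alpha\tau^2).
\]
By concavity,
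$z^\alpha-d^\alpha\ge\alpha z^{\alpha-1}(z-d)\ge\alpha z^{\alpha-1}/N$.
The left side of (\ref{eq:tilt}) is therefore at least
\[
2\alpha z^\alpha\tau^2+\frac{1+\alpha z^{\alpha-1}}{N}
\ \ge\ 2\tau\sqrt{\frac{2\alpha z^\alpha+2\alpha^2z^{2\alpha-1}}{N}},
\]
by the inequality of arithmetic and geometric means. Recall that
$\alpha\le1/2$, and note that $\alpha^\alpha\ge e^{-1/e}>1/2$. If
$z\ge\alpha$, then $2\alpha z^\alpha\ge\alpha$. If $z<\alpha$, then
$2\alpha^2z^{2\alpha-1}\ge2\alpha\cdot\alpha^{2\alpha}\ge\alpha/2$. In
both cases the last expression is at least
$\tau\sqrt{\alpha/N}=\tau/s$.
\end{proof}

Suppose now that a process $p$ has the same state in all corners of a
block $X$, and that its next step is a flip with distribution $\mu$. An
\emph{assignment} $a$ chooses an outcome in the support of $\mu$ for
each corner. We write $Xa$ for the block in which $p$ has made its flip
with these outcomes. Let $\hat\mu$ be the distribution on assignments
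that draws one outcome from $\mu$ and gives it to every corner.

All we will need later is one assignment for which $Xa$ is good. The
stronger statement below is what passes from two halves to the block
that they form.

\begin{lemma}
\label{lem:flip}
If $X$ is good, then there is a distribution $\pi$ on assignments such
that $Xa$ is good for every $a$ in the support of $\pi$, and
\begin{equation}
\label{eq:flip}
\E_\pi\,\varphi(Xa)\ \ge\ \varphi(X)+\frac{\TV(\pi,\hat\mu)}{s}.
\end{equation}
\end{lemma}
\begin{proof}
We use induction on the dimension $j$ of $X$. Note that $c(Xa)=c(X)+1$
for every $a$.

Let $j=0$. By Lemma~\ref{lem:value}(c), $\E_\mu V(Xa)\ge V(X)>0$. This
has two consequences. First, some $Xa$ has positive value, so
$c(X)+1\le N$. Second, $\E_\mu d(Xa)\ge d(X)+1/N$. Let $\pi$ be given
by Lemma~\ref{lem:tilt} with $\nu=\mu$, $Z(a)=d(Xa)$, and $d=d(X)$. On
the support of $\pi$ we have $d(Xa)>0$. Since $c(Xa)\le N$, equation
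(\ref{eq:slack0}) then forces $V(Xa)>0$, so $Xa$ is good. Inequality
(\ref{eq:flip}) follows from (\ref{eq:tilt}).

Now let $j\ge1$. For $i=0,1$, let $\pi_i$ be the distribution that the
induction hypothesis gives for $X_i$, and let $\tau_i$ be the
corresponding total variation distance in (\ref{eq:flip}). Draw an
outcome $o$ from $\mu$. Using a maximal coupling for each half, draw an
assignment $a_i$ for $X_i$ whose marginal distribution is $\pi_i$ and
which gives $o$ to every corner of $X_i$ with probability $1-\tau_i$.
Let $\nu$ be the distribution of $a=(a_0,a_1)$. Except with probability
at most $\tau_0+\tau_1$, the assignment $a$ gives $o$ to every corner
of $X$. In particular,
\begin{equation}
\label{eq:coupling}
\TV(\nu,\hat\mu)\le\tau_0+\tau_1 .
\end{equation}

On the support of $\nu$ both halves of $Xa$ are good, so we may define
\begin{align*}
G(a)&=\varphi(X_0a_0)+\varphi(X_1a_1)-\varphi(X_0)-\varphi(X_1),\\
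J(a)&=h(Xa)-h(X).
\end{align*}
By induction, $\E_\nu G\ge(\tau_0+\tau_1)/s$. The set $H(Xa)$ is either
$H(X)$ or $H(X)\cup\{p\}$, and it is $H(X)$ when $a$ is constant. Hence
$0\le J\le1$ and $\E_\nu J\le\tau_0+\tau_1$. By (\ref{eq:slack}),
\begin{equation}
\label{eq:change}
d(Xa)=d(X)+\frac{G(a)-J(a)/s}{L_j}+\frac1N ,
\end{equation}
so $\E_\nu d(Xa)\ge d(X)+1/N$.

Let $\pi$ be given by Lemma~\ref{lem:tilt} with this $\nu$,
$Z(a)=d(Xa)$, and $d=d(X)$. Then $Xa$ is good on the support of $\pi$.
Let $\tau=\TV(\pi,\nu)$. The first claim of Lemma~\ref{lem:tilt},
together with (\ref{eq:change}), gives
$\E_\pi[G-J/s]\ge\E_\nu[G-J/s]$. Since $0\le J\le1$, it follows that
\[
\E_\pi G\ \ge\ \E_\nu G-\frac{\E_\nu J-\E_\pi J}{s}
\ \ge\ \frac{\tau_0+\tau_1-\tau}{s}.
\]
By (\ref{eq:tilt}), the first term of the potential
(\ref{eq:potential}) rises by at least $2\tau/s$ in expectation under
$\pi$. Adding the two contributions and using (\ref{eq:coupling}),
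\[
\E_\pi\,\varphi(Xa)-\varphi(X)
\ \ge\ \frac{\tau+\tau_0+\tau_1}{s}
\ \ge\ \frac{\TV(\pi,\hat\mu)}{s}.
\]
\end{proof}

\section{Grids of executions}
\label{sec:grids}

We now assemble blocks into a grid, and we advance the grid until every
cell contains a decided process that cannot tell its corners apart.

\subsection{Execution grids}

A \emph{cell} in $\mathbb{R}^m$ is a product of $m$ sets, each of the
form $\{a\}$ or $[a,a+1]$ for an integer $a$. Its \emph{directions} are
the coordinates in which it is an interval. Every cell is a face of
itself, and a \emph{vertex} is a cell with no directions. A \emph{grid}
is a finite collection of cells of dimension at most $k$ that is closed
under taking faces. If each vertex of a grid is labeled with a finite
execution, then a cell together with an ordering of its directions
determines a block. In each direction, the lower endpoint has index $0$.

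Neighboring executions may differ in the contents of the registers, and
a process that reads such a register could tell them apart. We remove
these differences by overwriting them, as in a covering
argument~\cite{BL}. We identify a write with the state of the process
that is about to perform it. In a given execution, a write $w$ is
\emph{poised} if its process is in state $w$, and it is \emph{current}
if it is the last write that has been performed on its register. No
write is both poised and current in the same execution. The initial
value of each register is treated as a write that precedes every
execution and is never poised.

\begin{definition}
\label{def:grid}
An \emph{execution grid} is a grid together with a finite execution at
each vertex, an ordering of the directions of each cell, and a write
$w(Q,x)$ to $x$ for each cell $Q$ and register $x$, such that:
\begin{enumerate}
\item[(G1)] The ordering of each cell restricts to the orderings of its
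faces, and the block of each cell is good.
\item[(G2)] The write $w(Q,x)$ is current at some vertex of $Q$.
\item[(G3)] If $R$ is a face of $Q$, then either $w(R,x)=w(Q,x)$, or
$w(Q,x)$ is poised at every vertex of $R$.
\end{enumerate}
\end{definition}

For a vertex $u$, (G2) says that $w(u,x)$ is the current write to $x$
at $u$. By (G3), the write $w(Q,x)$ is thus either current or poised at
each vertex of $Q$. To \emph{flush} $x$ in $Q$ is to perform $w(Q,x)$
at each vertex of $Q$ where it is poised. Afterwards $w(Q,x)$ is
current at all of the vertices, so they agree on the value of $x$.

\subsection{Refining a grid}

Given a grid $K$, let $K'$ be the grid obtained by scaling $K$ by a
factor of $3$ and cutting it into unit cells. For a cell $Z$ of $K'$,
let $P(Z)$ be the smallest cell of $K$ that contains $Z/3$. For a
vertex $y$ of $K'$, let $u(y)$ be the integer point nearest to $y/3$,
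which is a vertex of $P(y)$.

Call a direction of $Z$ \emph{old} if the interval of $Z$ in that
direction has the form $[3a+1,3a+2]$, and \emph{new} otherwise. A
\emph{slice} of $Z$ is a face obtained by fixing the coordinates in all
of the new directions. Moving between vertices of $Z$ in an old
direction changes $u(y)$ but not $P(y)$, while moving in a new
direction changes $P(y)$ but not $u(y)$. The following facts can be
checked one coordinate at a time.
\begin{enumerate}
\item[(F1)] As $y$ ranges over the vertices of $Z$, the points $u(y)$
form the vertices of a cell $F(Z)$ of $K$, whose directions are the old
directions of $Z$. On each slice, $u$ is a translation onto $F(Z)$ and
$P(y)$ is constant.
\item[(F2)] For every vertex $y$ of $Z$ we have
$F(Z)\subseteq P(y)\subseteq P(Z)$, and $P(y)=P(Z)$ for some such $y$.
\item[(F3)] If $Y$ is a face of $Z$, then $F(Y)\subseteq F(Z)$ and
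$P(Y)\subseteq P(Z)$.
\end{enumerate}

\begin{lemma}
\label{lem:refine}
Let $K$ be an execution grid, and let $\sigma$ be a state of a process
$p$. Then $K'$ can be made into an execution grid such that:
\begin{enumerate}
\item[(a)] The execution at each vertex $y$ extends the execution at
$u(y)$.
\item[(b)] Suppose that a process $q$ has the same state $\rho$ at all
vertices of $P(Z)$. Then in the extension at each vertex of $Z$, the
process $q$ takes one step if $\rho=\sigma$, and no step otherwise.
\end{enumerate}
\end{lemma}
\begin{proof}
Call a cell $R$ of $K$ \emph{active} if $p$ is in state $\sigma$ at all
of its vertices. Each cell $R$ applies the following \emph{action} to
its own copy of its block.
\begin{itemize}
\item Suppose $\sigma$ calls for a flip. If $R$ is active, then $p$
makes the flip, with an assignment from the support of the distribution
in Lemma~\ref{lem:flip}. Otherwise nothing happens.
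\item Suppose $\sigma$ calls for a write. If $R$ is active, then $p$
performs the write at every vertex. Otherwise nothing happens.
\item Suppose $\sigma$ calls for a read of $x$. First $x$ is flushed in
$R$, whether or not $R$ is active. Then, if $R$ is active, $p$ reads
$x$ at every vertex.
\end{itemize}
Each action leaves the block of $R$ good. For a flip this is
Lemma~\ref{lem:flip}. In the other two cases
Lemma~\ref{lem:deterministic} applies, because the write and the flush
take equal states to equal states, and the read returns the same value
at every vertex.

Label each vertex $y$ of $K'$ with the execution that the action of
$P(y)$ produces at $u(y)$. Order the directions of each cell $Z$ by
listing the old ones first, in the order of $F(Z)$, and then the new
ones, in increasing order of coordinate. By (F3), these orderings
restrict correctly to faces.

Claim (a) is immediate. For (b), recall that each $P(y)$ is a face of
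$P(Z)$. If $\rho=\sigma$, then all of these faces are active, and $q=p$
takes one step. If $\rho\ne\sigma$, then $q$ can move only in the flush
of some face $R$ with $w(R,x)=\rho$. But $\rho$ would then be poised at
every vertex of $R$, contrary to (G2).

\smallskip\noindent\emph{The blocks are good.}
Fix a cell $Z$ of $K'$. We show by induction on $\ell$ that every face
of $Z$ whose directions are all of the old ones and the first $\ell$
new ones has a good block. For $\ell=0$ the face is a slice. By (F1)
and (F2), its block is a face of the block produced by the action of a
single cell $P(y)$, so it is good by Lemma~\ref{lem:good}(d).

For $\ell\ge1$, let $X$ be the block of the face. Its halves are good
by induction. Corresponding corners $y$ and $y'$ have $u(y)=u(y')$, so
they extend the same execution. Every process in $H(X)$ is therefore
moved by the action of $P(y)$ for some vertex $y$ of $Z$. There are at
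most $2^k$ such actions, and each moves at most one process other than
$p$. Thus $|H(X)|\le2^k+1$, and $X$ is good by (\ref{eq:constants}) and
Lemma~\ref{lem:good}(b). This proves (G1).

\smallskip\noindent\emph{The designated writes.}
It remains to choose writes $w'(Z,x)$ that satisfy (G2) and (G3). Fix a
register $x$, and let $Y$ denote a face of $Z$. There are three cases.
\begin{enumerate}
\item The step $\sigma$ does not access $x$. Put $w'(Z,x)=w(F(Z),x)$.
No action writes to $x$ or moves a process that is poised to write to
$x$. Hence writes to $x$ that are current or poised at $u(y)$ remain so
at $y$, and (G2) and (G3) are inherited through (F1) and (F3).

\item The step $\sigma$ writes to $x$. If $P(y)$ is inactive for every
vertex $y$ of $Z$, put $w'(Z,x)=w(F(Z),x)$. No steps are added at the
vertices of $Z$, and both conditions are inherited as in the first
case.

Otherwise put $w'(Z,x)=\sigma$. By (F2), $p$ is in state $\sigma$ at
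every vertex of $F(Z)$. So at a vertex $y$ of $Z$, the write $\sigma$
is current if $P(y)$ is active, and is poised if it is not. This gives
(G2). If $P(y)$ is active for some vertex $y$ of $Y$, then
$w'(Y,x)=\sigma$, and otherwise $\sigma$ is poised throughout $Y$. This
gives (G3).

\item The step $\sigma$ reads $x$. Put $w'(Z,x)=w(P(Z),x)$. Because of
the flush, $w(P(y),x)$ is current at each vertex $y$, so (G2) follows
from (F2).

For (G3), let $w=w(P(Z),x)$ and suppose that $w(P(Y),x)\ne w$. By (F3)
and (G3) for $K$, the write $w$ is poised at every vertex of $P(Y)$.
Let $y$ be a vertex of $Y$. Then $w$ is poised at every vertex of
$P(y)$, so $w(P(y),x)\ne w$ by (G2) for $K$. The action of $P(y)$
therefore does not perform $w$, and $w$ is still poised at $y$.
\end{enumerate}
\end{proof}

\subsection{The derandomization theorem}

A \emph{round} of refinement lists the finitely many process states
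that occur at the vertices of the grid, and then applies
Lemma~\ref{lem:refine} once for each state on the list. We have no
bound on the number of reads and writes that the protocol performs, so
we use compactness to show that finitely many rounds suffice.

\begin{lemma}
\label{lem:terminate}
Suppose that $t\ge2B$. Starting from any execution grid, after finitely
many rounds more than $B$ processes have decided at every vertex.
\end{lemma}
\begin{proof}
Consider pairs $(Z,y)$ consisting of a cell and one of its vertices.
Each refinement maps such a pair to the pair $(P(Z),u(y))$ of the
previous grid. Composing these maps over each round arranges the pairs
that exist after $0,1,2,\ldots$ rounds into a forest whose levels are
finite. Call a pair \emph{unfinished} if at most $B$ processes have
decided at its vertex. By Lemma~\ref{lem:refine}(a), every ancestor of
an unfinished pair is unfinished.

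If the lemma is false, then K\"onig's lemma gives an infinite path
$(Q_0,y_0),(Q_1,y_1),\ldots$ of unfinished pairs. The execution $C_r$
at $y_r$ is a prefix of $C_{r+1}$. By Lemma~\ref{lem:good}(e), at least
$n-B$ processes have a single state throughout $Q_r$. By
Lemma~\ref{lem:refine}(b), each of them keeps that state throughout the
descendants of $Q_r$ until the state comes up on the list for the next
round, and it then takes a step. So at least $n-B$ processes take a
step between $C_r$ and $C_{r+1}$, for every $r$. The limit $C_\infty$
is therefore an infinite execution in which at most $B\le t$ processes
take only finitely many steps.

Each $C_r$ has positive value and so contains at most $N$ flips. Choose
$r$ so that $C_r$ contains all the flips of $C_\infty$. The adversary
that continues from $C_r$ by following the schedule of $C_\infty$ is
admissible, and it produces $C_\infty$ with probability $1$. Since
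$V(C_r)>0$, the execution $C_\infty$ must be successful. Hence at least
$n-B$ processes decide in it. But $n>t\ge2B$, so $n-B>B$, and some pair
on the path is not unfinished. This is a contradiction.
\end{proof}

We can now prove the main theorem.

\begin{theorem}
\label{thm:main}
Suppose that a colorless task of dimension $k\ge1$ has an
$(N,\Lambda)$-protocol that tolerates $t$ crashes, where
\[
t\ge200\,k\,2^k\sqrt{\Lambda N}.
\]
Then the task has a continuous solution, and hence a deterministic
wait-free protocol.
\end{theorem}
\begin{proof}
The hypothesis says that $t\ge2B$. Number the vertices of $\cI$ as
$1,\ldots,m$. Let $K_0$ be the grid whose cells make up the set
\[
\bigl\{a\in[0,n]^m:\ \textstyle\max_v a_v=n
\text{ and }\{v:a_v>0\}\in\cI\bigr\}.
\]
Its cells have dimension at most $k$. At a vertex $a$, place the
execution with no steps in which the input of process $p$ is the
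largest $v$ with $a_v\ge p$. All of these inputs lie in
$\{v:a_v>0\}$, so they form a simplex of $\cI$. Order the directions of
each cell by coordinate, and let every $w(Q,x)$ be the initial write to
$x$.

Conditions (G2) and (G3) are immediate. Each vertex is good by
Lemma~\ref{lem:value}(a). Raising $a_v$ by $1$ can change the input
only of process $a_v+1$, so the block $X$ of any cell of positive
dimension has $|H(X)|\le1$. By Lemma~\ref{lem:good}(b) and induction on
dimension, (G1) holds. Thus $K_0$ is an execution grid.

Let $K$ be the execution grid that Lemma~\ref{lem:terminate} produces
from $K_0$. For $S\in\cI$, let $K_S$ consist of the cells of $K$ on
which all coordinates outside $S$ are zero. If a coordinate of $y$ is
zero, then so is the same coordinate of $u(y)$. It follows that at
every vertex of $K_S$ all inputs lie in $S$.

At a vertex of a cell $Q$ of $K$, more than $B$ processes have decided.
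By Lemma~\ref{lem:good}(e), one of them has the same state at all
vertices of $Q$. Let $\chi(Q)$ be its decision. Consider a chain
$Q_0\subset\cdots\subset Q_r$ of cells of $K_S$, and let $y$ be a
vertex of $Q_0$. All of the values $\chi(Q_0),\ldots,\chi(Q_r)$ are
decided in the execution at $y$. This execution has positive value, so
by Lemma~\ref{lem:value}(b) and the monotonicity of $\Delta$, these
values form a simplex of $\Delta(S)$.

Chains of cells are the simplices of the barycentric subdivision of
$K$. So $\chi$ is a simplicial map from this subdivision to $\cO$ that
carries the subdivision of each $K_S$ into $\Delta(S)$. Finally,
$a\mapsto a/\sum_v a_v$ is a homeomorphism from the union of the cells
of $K$ onto $|\cI|$ that takes each $K_S$ onto $|S|$. Composing its
inverse with the realization of $\chi$ gives a continuous solution.
\end{proof}

\section{Applications}
\label{sec:applications}

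Theorem~\ref{thm:main} turns the deterministic impossibility of a
colorless task into a lower bound for randomized protocols. In this
section we state the resulting bounds and show that they are tight when
$k$ is fixed.

\subsection{Set agreement}

\begin{theorem}
\label{thm:set}
Consider $k$-set agreement, or any other colorless task of dimension
$k\ge1$ that has no continuous solution. Every protocol that solves it
and tolerates $t$ crashes makes more than
\[
\left(\frac{t}{400\,k\,2^k}\right)^2-\frac12
\]
flips in expectation. Every wait-free protocol that solves it performs
more than
\[
\left(\frac{n-1}{400\,k\,2^k}\right)^2-n-\frac12
\]
register operations in expectation.
\end{theorem}
\begin{proof}
For set agreement on more than $k+1$ values, restrict the inputs to
$k+1$ of them. Let $F$ be the expected number of flips, which we may
assume is finite, and let $N=\lfloor2F\rfloor+1$. By Markov's
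inequality, the execution is successful with probability at least
$1/2>e^{-2}$, so we have an $(N,2)$-protocol. Theorem~\ref{thm:main}
gives $t<200\,k\,2^k\sqrt{2N}$. The first bound follows because
$N\le2F+1$.

For the second bound, we may assume that each process halts when it
decides, since the protocol is wait-free. A run of consecutive flips by
one process is then finite with probability $1$. Replace each maximal
run by a single flip whose outcome is the whole sequence of results. An
adversary for the new protocol is an adversary for the old one that
schedules each run without interruption. In the new protocol, each
process makes at most one more flip than it makes register operations.
Now apply the first bound with $t=n-1$.
\end{proof}

The matching upper bounds come from the binary consensus protocol of
Attiya and Censor~\cite{AC}, which uses an expected $O(r^2)$ operations
and flips for $r$ processes. A standard tournament extends it to
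arbitrary inputs. Place the processes at the leaves of a balanced
binary tree. At each internal node, the processes from each subtree
write the value on which they have agreed, and binary consensus selects
one of the two sides. The total expected cost is
$\sum_i2^i\,O((r/2^i)^2)=O(r^2)$. To tolerate $t$ crashes with $O(t^2)$
flips, let $t+1$ processes run this protocol and publish the result,
while the others wait to read it.

\begin{corollary}
\label{cor:set}
For every fixed $k\ge1$, wait-free randomized $k$-set agreement has
expected total work $\Theta(n^2)$. Tolerating $t$ crashes takes
$\Theta(t^2)$ expected flips as $t\to\infty$, uniformly in $n>t$.
\end{corollary}

\subsection{A gap for colorless tasks}

Consensus solves every colorless task: the processes agree on one input
$v$, and all of them decide a fixed vertex of $\Delta(\{v\})$.
Combining this observation with Theorem~\ref{thm:set} shows that there
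are no tasks of intermediate difficulty.

\begin{corollary}
\label{cor:gap}
For every fixed colorless task, exactly one of the following holds.
\begin{enumerate}
\item The task has a deterministic wait-free protocol for every $n$.
\item The task takes $\Theta(t^2)$ expected flips to solve with $t$
crashes, and $\Theta(n^2)$ expected total work to solve wait-free.
\end{enumerate}
\end{corollary}

Here a task of dimension $0$ always has a continuous solution, and so
falls in the first case.

\subsection{Coin flips and the probability of success}

A protocol with too few coins can still succeed by luck.
Theorem~\ref{thm:main} determines how often, up to a constant factor in
the exponent. Let $\gamma_k=(200\,k\,2^k)^{-2}$.

\begin{theorem}
\label{thm:tradeoff}
Fix $k\ge1$, and let $11(t+1)\le N\le\gamma_kt^2/2$. The best
probability of a successful execution that a protocol for $k$-set
agreement on $\{0,\ldots,k\}$ can guarantee, with $N$ flips and $t$
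crashes, is $\exp(-\Theta(t^2/N))$.
\end{theorem}
\begin{proof}
Taking $\Lambda=\gamma_kt^2/N\ge2$ in Theorem~\ref{thm:main} shows that
no protocol guarantees probability $\exp(-\gamma_kt^2/N)$.

For the other direction we use voting up to a fixed quota, as
in~\cite{BR}. Designate $r=t+1$ processes as workers, and let $M=N-r$.
Each worker publishes its decision, and every other process waits for a
published decision and adopts it. A worker whose input is at least $2$
decides that input. A worker with input $b\in\{0,1\}$ sets a flag for
$b$ and then reads the flag for $1-b$. If that flag is not set, the
worker decides $b$.

Otherwise both $0$ and $1$ are inputs, and the worker repeats the
following loop. It reads the vote registers of all workers. If it sees
at least $M$ votes, it decides $1$ if their sum is positive and $0$ if
not, and it leaves the loop. If it sees fewer, it flips a fair $\pm1$
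coin and appends the outcome to its own vote register.

Every decision is an input, and every process that keeps taking steps
decides. Once $M$ votes have been written, every iteration that begins
later is the last for its worker. So each worker makes at most one flip
beyond these $M$, and there are at most $M+r=N$ flips in all. A worker
that leaves the loop has seen at least $M$ of them. It therefore misses
at most $r$ of the first $M$ flips and sees at most $r$ later ones, and
its sum is within $2r$ of the sum of the first $M$ flips.

If no flag is ever set, then neither $0$ nor $1$ is decided. Otherwise
let $b$ be the value whose flag is set first. This value is determined
before any flip, and $1-b$ cannot be decided at the flag test. Regard
the flips as successive terms of a sequence of independent signs. If
the sum of the first $M$ terms exceeds $2r$ in the direction that
favors $b$, then $1-b$ is never decided, and the execution is
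successful. Since $10r\le M\le r^2$, the standard lower estimate for
the binomial tail shows that this event has probability
$\exp(-O(r^2/M))=\exp(-O(t^2/N))$.
\end{proof}

\section{Conclusions}
\label{sec:conclusions}

Against a strong adversary, $k$-set agreement costs as much as
consensus for every fixed $k$, both in total work and in coin flips.
The same holds for every fixed colorless task that cannot be solved
deterministically. The proof uses nothing about the task beyond its
dimension and the absence of a continuous solution.

Section~\ref{sec:related} describes the work closest to ours in
technique, and Section~\ref{sec:open} describes what remains open.

\subsection{Related work}
\label{sec:related}

Arranging executions in a $k$-dimensional complex, and coloring it with
the decisions of processes that cannot distinguish neighboring
executions, is the method of the deterministic impossibility
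proofs~\cite{BG,HS,SZ}. It is also the method of the synchronous lower
bound of Chaudhuri {\em et al.}~\cite{CHLT}, whose grid of executions
is the closest to ours. Measuring a configuration by the probabilities
that an adversary can achieve from it is common to the lower bounds for
randomized consensus~\cite{Aspnes,BB,AC}.

Steering a random process one outcome at a time, and bounding the
number of altered outcomes by relative entropy, is the coupling method
of Marton~\cite{Marton}. Related ideas underlie the tampering attacks
of Etesami {\em et al.}~\cite{EMM} and of Haitner and
Karidi-Heller~\cite{HK}, as well as Efron's recent lower bound for
synchronous Byzantine agreement~\cite{Efron}. In those attacks it is
the adversary that replaces the outcomes, which an adversary limited to
scheduling and crashes cannot do. In our proof the outcomes are chosen
only in the analysis. The additional ingredient is the potential of
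Definition~\ref{def:good}, which allows the steering to be restarted
from any good block and to be nested to depth $k$.

Randomized set agreement protocols for message-passing systems have
been given by Most\'efaoui {\em et al.}~\cite{MMR}. For synchronous
consensus, Hajiaghayi {\em et al.}~\cite{HKO} prove a trade-off between
running time and the amount of randomness.

\subsection{Open problems}
\label{sec:open}

We have not determined the cost of $k$-set agreement when $k$ grows
with $n$. Dividing the processes into $k$ groups that each run
consensus uses $O(n^2/k)$ work, while the leading term of our lower
bound is of order $n^2/(k^24^k)$. The exponent of $n$ is thus $2-o(1)$
for all $k=o(\log n)$, but the gap is exponential in $k$. The loss
occurs because a block must accommodate all $2^k$ of its corners at
once. A construction that used simplices in place of cubes might avoid
it.

It would also be interesting to extend Corollary~\ref{cor:gap} to tasks
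such as renaming, in which the legal outputs depend on which processes
produce them.

\end{document}
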